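\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\surf}{\mathscr{S}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eg}{\operatorname{eg}}
\newcommand{\poly}{\operatorname{poly}}

\title{Crossing Number Problems in Linear Time\\ with Single-Exponential Parameter Dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Colin de Verdi\`ere and Hlin\v{e}n\'y gave a framework that covers many crossing number problems on surfaces. It yields algorithms that are either quadratic in the input size~$n$ and exponential in a polynomial of the parameters, or linear in~$n$ with an unspecified dependence on the parameters.

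We solve every problem of this framework in time $c^{O(r)}k^{O(k)}\cdot n$, apart from tests on small drawings whose number does not depend on~$n$. Here $c$ is the number of edge colors, $r$ bounds the total multiplicity of the intersection points, and $k$ is the sum of~$r$, the topological size of the surface, and the number of allowed modifications of the graph. The modifications may now include vertex deletions. If the surface is fixed, the graph is not modified, and all intersections are ordinary crossings, the time drops to $(c+1)^{O(r)}\cdot n$. In particular, one can decide in time $2^{O(t)}\cdot n$ whether a graph has crossing number at most~$t$, as conjectured by Grohe. Under the Exponential Time Hypothesis, the factor $c^{O(r)}$ is optimal for the framework.
\end{abstract}

\section{Introduction}

The \emph{crossing number problem} asks whether a graph of size~$n$ can be drawn in the plane with at most $t$ crossings. Its many variants~\cite{Schaefer} change the surface, restrict how edges may cross, or allow the graph to be edited first. This paper gives linear-time algorithms with a small dependence on the parameter for the problem and for a large family of its variants.

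\paragraph{A framework for many crossing numbers.}
Colin de Verdi\`ere and Hlin\v{e}n\'y~\cite{CH} describe a variant by a class~$\DD$ of allowed drawings, with $c$ edge colors, on a surface of topological size~$s$. The multiplicities of the intersection points of an allowed drawing sum to at most~$r$, and $p$ vertex splits and $q$ edge removals may precede the drawing. Their main theorem solves all such problems in time $2^{\poly(c+s+r+p+q)}\cdot n^2$, up to the cost of testing membership in~$\DD$, or in time $f(c+s+r+p+q)\cdot n$ for an unspecified function~$f$. The proof goes through embeddings of graphs in 2-complexes~\cite{CM}, and the linear bound also uses~\cite{GKST}.

\paragraph{Existing algorithms for the traditional version.}
Grohe~\cite{Grohe} gave an $f(t)\cdot n^2$-time algorithm and conjectured that time $2^{O(t)}\cdot n$ is achievable. Kawarabayashi and Reed~\cite{KR} outlined an $f(t)\cdot n$-time algorithm. The best bound we know of is $2^{O(t\log t)}\cdot n$, due to Lokshtanov, Panolan, Saurabh, Sharma, Xue, and Zehavi~\cite{LPSSXZ}. As discussed in~\cite{CH}, their method is specific to the plane and seems hard to adapt to other variants.

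\paragraph{Existing algorithms for other variants.}
Two further frameworks~\cite{MR,HKP} treat restricted crossing patterns in the plane through Courcelle's theorem. Jansen, Lokshtanov, and Saurabh~\cite{JLS} decide in time $2^{O(d\log d)}\cdot n$ whether deleting $d$ vertices makes a graph planar. For a surface of genus~$g$, Kociumaka and Pilipczuk~\cite{KP} obtained time $2^{C_g d^2\log d}\cdot n^{O(1)}$ and conjectured that this can be improved as in the planar case; see~\cite{MST} for other modifications. Embeddability in a fixed surface can be tested in linear time~\cite{Mohar,KMR}.

\paragraph{New contributions.}
We add $d$ vertex deletions to the framework and put $k=s+r+p+q+d$. We solve all its problems in time $c^{O(r)}k^{O(k)}\cdot n$, which improves both bounds of~\cite{CH}. If all intersections are ordinary crossings and $p=q=d=0$, the base~$k$ can be replaced by~$s+1$. This proves Grohe's conjecture, and extends it to every fixed surface and to many drawing styles. We also show that the factor $c^{O(r)}$ is necessary in the framework.

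\paragraph{Comparison with earlier techniques.}
The proof has three parts, each of which builds on known ideas.

The first is a dynamic program over reduced partial embeddings, in the spirit of~\cite{KMR,JLS,KP,CM}. Such programs are slightly superexponential because the $w$ vertices of a separator can be arranged in $w!$ ways. We connect these vertices by a low-degree tree of the graph itself, which leaves only exponentially many arrangements in a drawing with few crossings. Counting noncrossing objects is a familiar device~\cite{DFT}. So are low-degree trees in 3-connected embedded graphs~\cite{Barnette} and the gradual relaxation of degree constraints~\cite{SL}.

The second part reduces the treewidth to~$O(k)$. It uses layering and contraction~\cite{Baker,Klein,DHM}, and the fact that few faces of a rigid graph can be drawn differently, as shown for grids in~\cite{GRS}. Layering alone loses a factor of the genus. We avoid this loss by also contracting most of a system of paths that cuts the surface open.

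The third part is a recursion on smaller graphs, as in~\cite{Bodlaender,JLS}. It replaces constant-size subgraphs by minors of themselves~\cite{FLMS}, and relies on a linear size bound similar to that of~\cite{BST}. We never create a vertex of large degree, so the crossing number grows by only a constant factor over the entire recursion.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} collects the tools, Section~\ref{sec:main} states the main theorem, and Section~\ref{sec:proof} proves it. Applications are in Section~\ref{sec:appl}, the lower bound is in Section~\ref{sec:lower}, and Section~\ref{sec:concl} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Graphs, surfaces, and drawings.}
We use the terminology of~\cite{CH}. Graphs may have loops and parallel edges; the \emph{size} of a graph counts its vertices and edges. We write $N(C)$ for the set of neighbors of a vertex set~$C$. A \emph{vertex split} moves some half-edges at a vertex to a new copy of that vertex. Surfaces are compact, and may be disconnected or have boundary. Genus means Euler genus. The \emph{topological size} of a surface is its total genus plus its numbers of connected components and of boundary components.

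Drawings are piecewise linear and avoid the boundary. Edges avoid the vertices, except at their ends, and have finitely many intersection points. The \emph{intersecting size} of a drawing is the sum, over these points, of the number of passages of edges through them. A drawing is \emph{normal} if each intersection point is a proper crossing of two passages. An edge is \emph{intersected} if it contains an intersection point. A drawing is \emph{represented} by edge-disjoint walks in a triangulation of the surface. With $m$ triangles and $c$ colors, a representation has size~$O(mc)$.

\begin{lemma}\label{lem:enum}
Let $\surf$ have topological size~$s$, and let $N\ge s+r$. Consider the uncolored drawings on~$\surf$ with at most $N$ edges, no isolated vertex, and intersecting size at most~$r$. One can list them up to homeomorphism, each represented with $O(N)$ triangles, in time~$N^{O(N)}$. The normal ones can be listed in time $2^{O(N)}s^{O(s)}$.
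\end{lemma}
\begin{proof}
By~\cite[Lemma~4.3]{CH}, $O(N)$ triangles suffice, so the first bound follows by trying all gluings and all walks.

For the second, cap the boundary components with marked faces, and consider a connected map of genus~$g$ with $m$ edges. By a tree--cotree decomposition~\cite{Eppstein}, it arises from a plane tree by adding $g$ edges, which leaves a single face, and then adding noncrossing chords in that face. There are $2^{O(m)}m^{O(g)}$ ways to do so. Hence we can generate all triangulations in time $2^{O(N)}N^{O(s)}\le 2^{O(N)}s^{O(s)}$. A normal drawing in a given triangulation is determined by its vertices and by the edges it uses, because the walks go straight through each crossing.
\end{proof}

\paragraph{Schemes.}
A \emph{scheme} is a graph with a signed rotation system~\cite[Section~3.3]{MT}. \emph{Flipping} a vertex reverses its rotation and the signs of its non-loop edges. A \emph{corner} is the gap between consecutive half-edges at a vertex. Capping the facial walks of a scheme~$H$ gives a closed surface, whose total genus is denoted by~$\eg(H)$. Subgraphs inherit schemes of no larger genus. An embedding in a surface, together with a local orientation at each vertex, induces a scheme whose genus is at most that of the surface. This scheme has genus zero if and only if the mod~2 intersection form vanishes on the cycles of the graph.

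A simple graph of genus at most~$g$ with $\nu$ vertices has at most $3\nu+3g$ edges, and at most $2\nu+2g$ if it is bipartite. Thus, if $G$ has genus at most~$g$ and $R\subseteq V(G)$, every family~$\mathcal C$ of components of $G-R$ satisfies
\begin{equation}\label{eq:euler}
\sum_{C\in\mathcal C}\bigl(|N(C)|-2\bigr)\le 2|R|+2g .
\end{equation}

\begin{lemma}\label{lem:contract}
If $C$ is a connected subgraph of a scheme~$H$, one can compute in linear time a scheme of $H/C$ of genus at most $\eg(H)-\eg(C)$.
\end{lemma}
\begin{proof}
Replace a regular neighborhood of~$C$ by a sphere with the same number of holes. Place a vertex in this sphere and join it, hole by hole, to the edges that enter.
\end{proof}

\paragraph{Radial distance and face-width.}
The \emph{nodes} of the \emph{radial graph} of a connected scheme are its vertices and faces, and it has one edge per corner. \emph{Distance} always means distance in the radial graph. The \emph{face-width} of a connected scheme of positive genus is half the length of a shortest noncontractible radial cycle.

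\begin{lemma}\label{lem:cut}
In a scheme of genus~$g$ and size~$n$, one can delete in time $O((g+1)^2n)$ at most $4g$ vertices so that every component has genus zero or face-width at least three.
\end{lemma}
\begin{proof}
While there is a noncontractible radial cycle of length at most four, find one in time $O(gn)$~\cite{CCL} and delete its at most two vertices. This lowers the total genus or divides the surface into two parts of positive genus. In both cases the sum of $\max(2\eg-1,0)$ over the components decreases.
\end{proof}

\paragraph{Tutte decompositions.}
Ignoring loops and parallel edges, a connected graph has a rooted tree decomposition with the following properties, computable in linear time~\cite{HT}. Each torso is a topological minor of the graph, and is 3-connected, a cycle, or has at most two vertices. We call the 3-connected torsos \emph{cores}. The \emph{adhesion set} shared by a torso and its parent is a vertex or an edge of both. In the latter case both torsos are cores or cycles, and the edge is the \emph{parent edge} of the child. Torsos that share an edge are children of the highest among them.

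We use results of Robertson and Vitray~\cite{RV}; see also~\cite[Section~5.5]{MT}. A connected scheme of positive genus and face-width at least three has exactly one nonplanar core, whose induced scheme again has face-width at least three. A 3-connected scheme of genus zero or of face-width at least three is \emph{polyhedral}: its faces are bounded by induced cycles, and two of these share at most a vertex or an edge.

\paragraph{Treewidth.}
In time $2^{O(w)}n$ one can find a tree decomposition of width $O(w)$ or conclude that the treewidth exceeds~$w$~\cite{Korhonen}. A planar graph with a spanning tree of depth~$h$ has treewidth $O(h)$. A planar graph of treewidth~$w$ has a grid minor of side $\Omega(w)$~\cite{RST}. The carving width of the medial graph of a plane graph is twice the branchwidth of that graph~\cite{ST}. Consequently, replacing the vertices of a plane graph by small facial cycles through their half-edges increases the treewidth by at most a constant factor.

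\section{The framework: description and main result}\label{sec:main}

Let $\DD$ be a class of drawings on a surface~$\surf$, with edge colors in $\{1,\dots,c\}$. Following~\cite{CH}, we call $\DD$ \emph{stable} if it is closed under self-homeomorphisms of~$\surf$, under removing vertices and edges, and under adding vertices and edges of any color without creating intersections. Membership in a stable class therefore depends only on the intersected edges and their ends.

\medskip
\noindent\fbox{\begin{minipage}{0.97\linewidth}
\textsc{$\DD$-Crossing Problem with Modifications}\\
\textbf{Input:} a colored graph $G$ and nonnegative integers $d,p,q_1,\dots,q_c$.\\
\textbf{Question:} Can one delete at most $d$ vertices, remove at most $q_i$ edges of each color~$i$, and then perform at most $p$ vertex splits, so that the result has a drawing in~$\DD$?
\end{minipage}}
\medskip

The modifications and the drawing together form a \emph{solution}. The case $d=0$ is the problem of~\cite[Theorem~3.2]{CH}.

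\begin{theorem}\label{thm:main}
Let $\DD$ be a stable class of $c$-colored drawings on a surface~$\surf$ of topological size~$s$. Suppose that we are given a bound~$r$ on the intersecting size of its drawings, and an algorithm that tests membership in~$\DD$ of representations of size at most~$j$ in time~$\delta(j)$. Let $n$ be the size of the input, and put $q=\sum_iq_i$ and $k=s+r+p+q+d$. The \textsc{$\DD$-Crossing Problem with Modifications} can be solved
\begin{enumerate}
\item[(a)] in time $c^{O(r)}\,k^{O(k)}\cdot\bigl(n+\delta(O((s+r)c))\bigr)$;
\item[(b)] in time $c^{O(r)}\,(s+1)^{O(k)}\cdot\bigl(n+\delta(O((s+r)c))\bigr)$, if all drawings in~$\DD$ are normal and $p=q=d=0$.
\end{enumerate}
\end{theorem}

Both algorithms are deterministic and uniform, and all hidden constants are absolute. Take the sphere, one color, and the normal drawings with at most $t$ crossings, so that $s=1$ and $r=2t$. Part~(b) then gives Grohe's conjecture.

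\begin{corollary}\label{cor:grohe}
One can decide in time $2^{O(t)}\cdot n$ whether a graph of size~$n$ has crossing number at most~$t$.
\end{corollary}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Overview}

A \emph{certificate} of~$G$ is a set $X\subseteq V(G)$ together with a scheme of $G-X$ of genus at most~$s$. Its \emph{order} is~$|X|$. Given a solution, \emph{mark} the deleted and split vertices, and the ends of the removed and intersected edges. The marked vertices give a certificate of order at most~$2k$.

In a \emph{framed graph}, some edges are \emph{frozen} and some disjoint cycles are called \emph{rings}. Every ring vertex has degree three, and its edges are frozen. A solution for a framed graph may not remove or intersect a frozen edge, nor delete or split its ends. Moreover, each ring must be a facial walk in the scheme of the non-intersected edges.

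\begin{proposition}\label{prop:dp}
Let $w=O(k)$. Within the time bound of Theorem~\ref{thm:main}(a) or~(b), respectively, one can solve the problem for a framed graph or conclude that its treewidth exceeds~$w$. With a positive answer one obtains the modifications of a solution, a set of at most $r$ non-frozen edges that includes all intersected edges, and the scheme induced on the other edges.
\end{proposition}

\begin{proposition}\label{prop:reduce}
Given an instance with a certificate of order $O(k)$, one can compute in time $(s+1)^{O(k)}n$ a family of $(s+1)^{O(k)}$ framed instances, of size $O(n)$ and with no larger parameters, such that:
\begin{enumerate}
\item[(i)] a solution of any of them gives a solution of the given instance, and the output of Proposition~\ref{prop:dp} can be translated in linear time;
\item[(ii)] if the given instance is positive, then one of them is positive and has treewidth~$O(k)$.
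\end{enumerate}
\end{proposition}

Together these solve the problem when a certificate is known. We find one by recursion. Let $\rho$ be an absolute constant, fixed in Section~\ref{sec:shrink}. A \emph{light minor} is obtained by repeatedly deleting an edge or a vertex, suppressing a vertex of degree two, or contracting an edge to a vertex of degree at most~$2\rho$.

\begin{proposition}\label{prop:shrink}
There are absolute constants $\gamma,\varepsilon>0$ with the following property. Let $G$ be a simple graph of size $n\ge\gamma k$ that has a certificate of order at most~$2k$, which need not be known. In time $O(n)$ one can compute a light minor~$G'$ of~$G$ of size at most $(1-\varepsilon)n$. Any certificate of~$G'$ of order~$y$ can be turned in time $O(n)$ into a certificate of~$G$ of order $O(y+k)$.
\end{proposition}

\subsection{Sketches}

A \emph{sketch} is a graph with some named vertices, the \emph{terminals}, and with at most $r$ colored edges, called \emph{reserved}. The other edges are \emph{free} and carry a scheme. Terminals and ends of reserved edges are \emph{fixed} vertices, and the other vertices are \emph{inner}.

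A drawing~$D$, with local orientations at its vertices, \emph{contains} a sketch if the sketch is a subgraph of the drawn graph, its free edges are not intersected in~$D$ and induce its scheme, and only its terminals have edges outside it. We simplify sketches by three rules.
\begin{enumerate}
\item[(R1)] Flip an inner vertex, or delete an isolated inner vertex.
\item[(R2)] Contract a positive non-loop free edge that has two inner ends, or has an inner end of degree at most two.
\item[(R3)] Delete a free edge~$e$ if some facial walk traverses $e$ exactly once and all its corners, except possibly the two at the ends of~$e$, are at inner vertices.
\end{enumerate}

\begin{lemma}\label{lem:local}
Suppose that two sketches differ by one rule. A drawing that contains either of them can be changed into a drawing that contains the other, without changing the reserved edges, the edges outside the sketch, or the local orientations at the terminals. In particular, membership in~$\DD$ is preserved.
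\end{lemma}
\begin{proof}
This is clear for~(R1). Contracting an edge between inner vertices, or undoing this, takes place in a disk that meets only free edges of the sketch. The remaining cases of~(R2) erase a pendant edge or forget a subdivision vertex, and are easily undone.

Rule~(R3) erases~$e$. To undo it, draw $e$ alongside the rest of the facial walk, or as a small loop if that rest is empty. The edges of the walk are not intersected, and no edge of the drawing enters a corner at an inner vertex, so no intersection arises.
\end{proof}

The corresponding update of the rotations and signs takes time polynomial in the size of the sketch.

\begin{lemma}\label{lem:size}
Consider a sketch with $b$ fixed vertices and a scheme of genus at most~$g$, and declare $m$ free edges \emph{protected}. The rules can reduce it to size $O(b+g+m)$ without deleting or contracting a protected edge and without identifying two ends of protected edges.
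\end{lemma}
\begin{proof}
Temporarily make the ends of each protected edge terminals, and subdivide the edge by three more terminals. Then no rule removes a part of it, and any applicable rule is also applicable to the original sketch. So we may assume $m=0$. Apply the rules until the size cannot be decreased, even after flips, and consider the scheme of the free edges.

A component without fixed vertices is a single vertex with loops. It has positive genus, since otherwise (R3) deletes a loop. Hence there are at most $b+g$ components, and we may disregard those with at most three edges. In the others, inner vertices have degree at least three. Thus there are at most a third as many inner vertices as inner corners.

Give a face with $x$ fixed corners and $y$ inner corners the weight $x/2+y/6$. Euler's formula yields
\[
\sum_{\text{faces}}(\text{weight}-1)\le b+g .
\]
Consider a face of weight at most~$1$. If $x=0$, or if $x=2$ and $y=0$, then it traverses each of its edges twice, because (R3) does not apply. It then covers a whole component with at most three edges, which was excluded. So $x=1$. An edge at the fixed corner is traversed twice, for the same reason. Both corners next to that half-edge are then on the face, so they coincide, and the fixed vertex has degree one. Hence there are at most $b$ such faces, each of length at most four.

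Every other face has weight at least~$7/6$, so its weight minus one is at least $1/42$ of its length. The total length of the faces is therefore $O(b+g)$.
\end{proof}

\subsection{The dynamic program}

We prove Proposition~\ref{prop:dp}. Discard the isolated vertices of the framed graph~$G$. From a tree decomposition of width $O(k)$ we obtain a rooted binary tree whose leaves are the edges of~$G$. For a node~$t$ of this tree, let $B_t$ be the set of vertices incident both with an edge below~$t$ and with another edge. Let $B_t^+$ be the set of ends of the edge if $t$ is a leaf, and $B_{t_1}\cup B_{t_2}$ if $t$ has children $t_1,t_2$. The standard construction ensures that each $B_t^+$ lies in a bag.

Direct each ring, and tag the half-edges at each ring vertex as \emph{previous}, \emph{outer}, and \emph{next}. A ring is facial if and only if, for suitable local orientations, its edges are positive and the tags appear in this order at each of its vertices.

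A \emph{state} at~$t$ consists of:
\begin{itemize}
\item the number of copies of each vertex of~$B_t$, where zero means that it is deleted, using at most $p$ splits in total;
\item a sketch whose terminals are these copies, with the tags at ring vertices;
\item counters, within the budgets, for the removed edges of each color below~$t$ and for the deletions and splits of the vertices already forgotten.
\end{itemize}
The first and third items have $2^{O(k)}$ possible values. A \emph{prestate} is defined in the same way, with $B_t^+$ instead of~$B_t$.

At a leaf, we form all prestates. The edge is absent, because it is removed or an end is deleted, or it joins any copies of its ends, as a reserved edge of its color or as a free edge of either sign. A frozen edge must be free, with one copy of each end, and a ring edge must be positive.

At an internal node we use a list~$\LL_t$ of sketches of size at most $N=O(k)$, specified below. For each member of~$\LL_t$, we try all ways of writing it as the union of two sketches that share only terminals. If these are isomorphic to the sketches of two states of the children that agree on the numbers of copies, we obtain a prestate by adding the counters. An isomorphism test takes time $2^{O(N)}$~\cite{BL}.

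To turn a prestate into states, we forget the vertices of $B_t^+\setminus B_t$. We charge their deletions and splits to the counters, check the order of the tags at ring vertices, and let their copies cease to be terminals. We then store every sketch that can be reached by the rules, without deleting or contracting an edge at a terminal ring vertex. There are $2^{O(N)}$ such sketches, since each is determined by the deleted and contracted elements and by the flips.

We accept if some sketch of size $O(r+s)$ stored at the root has a drawing in~$\DD$ that contains it, with the free edges colored~$1$. To test this, we list the drawings of that size by Lemma~\ref{lem:enum}, choose the reserved edges, their colors, and the local orientations, and run the membership algorithm. This is the only use of that algorithm.

Suppose that we accept. Starting from the drawing found at the root, undo the rules from the top down using Lemma~\ref{lem:local}. A drawing that contains the sketch of a prestate contains the sketches of both child states, so this process reaches the leaves and produces a solution. It also produces the required output in time $k^{O(1)}n$.

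Conversely, take a solution, reserve its intersected edges, and choose local orientations suited to the rings. Process the tree from the bottom up. At each node, reduce the sketch inside the drawing by Lemmas~\ref{lem:local} and~\ref{lem:size}, protecting the edges at terminal ring vertices. All sketches met have size $O(k)$, and the last has size $O(r+s)$. So we accept, provided that the lists include the prestates met.

In case~(a), let $\LL_t$ consist of all sketches of size at most~$N$. There are $c^rk^{O(k)}$ of them, which proves Proposition~\ref{prop:dp} in this case.

\subsection{Shorter lists for normal drawings}

We now consider case~(b), where $k=r+s$.

\begin{lemma}\label{lem:tree}
Let $T$ be a simple 3-connected graph of size~$n$ that has a normal drawing on~$\surf$ with at most $r$ crossings. Without knowing the drawing, one can compute in time $k^{O(1)}n$ a spanning tree of~$T$ such that every subtree~$\sigma$ with at most $w$ leaves satisfies
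\[
\prod_{v:\ \deg_\sigma(v)\ge3}\deg_\sigma(v)!\ \le\ 2^{O(w)}(s+1)^{O(k)} .
\]
The tree can be required to contain, or to avoid, one given edge.
\end{lemma}
\begin{proof}
For a set $S$ of $x\ge3$ vertices, let $T_S$ be the simple graph obtained by contracting each component of $T-S$. We claim that
\begin{equation}\label{eq:sparse}
|E(T_S)|=O\bigl(x+s+\sqrt{r(x+s)}\,\bigr).
\end{equation}
We sample as in the usual proof of the crossing lemma. Keep each component~$C$, with its edges to~$S$, independently with probability~$\pi$. Turn the crossings within one kept component into vertices, and put a crosscap at each crossing between two different kept components. The expected number of crosscaps is at most~$\pi^2r$. By~\eqref{eq:euler},
\[
\pi\sum_C\bigl(|N(C)|-2\bigr)\le 2x+2s+2\pi^2r .
\]
Since $T$ is 3-connected, $|N(C)|-2\ge|N(C)|/3$. Likewise, the number $e$ of edges inside~$S$ satisfies $\pi e\le3x+3s+3\pi^2r$. Taking $\pi=1$ if $r\le x+s$, and $\pi=\sqrt{(x+s)/r}$ otherwise, proves~\eqref{eq:sparse}.

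Start with $S=V(T)$. While $x=|S|>6s$, \emph{release} from~$S$ the $\lfloor x/2\rfloor$ vertices of least degree in~$T_S$. In the last stage, release all of~$S$. After each release, take a spanning forest of the part of the current graph outside~$S$, add its edges to the tree, contract it, and discard loops and parallel edges. By~\eqref{eq:sparse}, this takes time $k^{O(1)}n$ in total. The final degree of a vertex is at most its degree in~$T_S$ when it is released. One edge exchange meets the requirement on the given edge, and raises each degree by at most one.

We bound the sum of $\deg_\sigma(v)\log\deg_\sigma(v)$ over the vertices of degree at least three in~$\sigma$. These degrees sum to at most~$3w$. A vertex released before the last stage has degree $O(1+\sqrt{r/x})$. Hence the stages with $x\ge r$ contribute $O(w)$ together. A stage with $x<r$ contributes $O(\sqrt{rx}\log(2r/x))$, and these terms sum to~$O(r)$. The vertices of the last stage have total degree $O(\sqrt{ks})$, and contribute
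\[
O\bigl(\sqrt{ks}\,\log(2k)\bigr)=O\bigl(\sqrt{ks}\,\log(2k/s)+k\log s\bigr)=O\bigl(k\log(s+1)\bigr).\qedhere
\]
\end{proof}

Compute the Tutte decomposition of each component of~$G$. Build the tree decomposition of~$G$ torso by torso, so that every bag lies in a core or consists of at most three vertices of one torso. In a positive instance, Lemma~\ref{lem:tree} applies to every core, so we reject if \eqref{eq:sparse} ever fails.

We construct a spanning forest~$\tau$ of~$G$ from the top down. Choose a spanning tree~$\tau_T$ of each torso~$T$, by Lemma~\ref{lem:tree} if $T$ is a core. For each edge $uv$ of~$\tau_T$ other than the parent edge, put $uv$ in~$\tau$ if it is an edge of~$G$, and otherwise \emph{appoint} one child with parent edge~$uv$. The tree of an appointed child must avoid its parent edge. The tree of any other child with a parent edge must contain it.

By induction, the part of~$\tau$ below a child is a spanning tree of that part of~$G$, except for a non-appointed child with parent edge~$uv$, where it consists of two trees that separate $u$ from~$v$. So $\tau$ has one tree per component of~$G$, and the least subtree of~$\tau$ containing $V(T)$ is a subdivision of~$\tau_T$.

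For a node~$t$, let $\tau_t$ be the least subtree of~$\tau$ containing~$B_t^+$, with the degree-two vertices outside $B_t^+$ suppressed. It has $O(k)$ vertices and can be computed in time $k^{O(1)}$ using least common ancestors. The number of isomorphisms from $\tau_t$ to any given tree is at most $|V(\tau_t)|\prod_v\deg(v)!$, which is $(s+1)^{O(k)}$ by Lemma~\ref{lem:tree}.

To generate~$\LL_t$, choose in all possible ways:
\begin{itemize}
\item a normal drawing with $O(k)$ edges, from Lemma~\ref{lem:enum};
\item a subgraph of it and an identification of this subgraph with a subdivision of~$\tau_t$, which names the terminals;
\item another subgraph as the sketch, with reserved edges, colors, tags, and local orientations.
\end{itemize}
This takes time $c^{O(r)}(s+1)^{O(k)}$.

It remains to reduce a solution in such a way that its prestates lie in these lists. Call the edges of~$\tau$ \emph{bold}. At each node, after forgetting, do the following to the sketch. First, an edge ceases to be bold if it is not on a bold path of the sketch between two terminals. Second, contract bold edges with two inner ends, one of which has exactly two bold edges, as long as possible. Now the sketch has $O(k)$ bold edges, because its bold forest has $O(k)$ leaves and fixed vertices. Third, protect these edges too, and apply Lemma~\ref{lem:size}.

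A bold path between vertices that have not been forgotten enters and leaves the sketch at terminals. Thus, when we reach a later node~$t$, the bold edges still contain a subdivision of~$\tau_t$. Take the union of this subdivision and the sketch of the prestate at~$t$, and suppress the degree-two vertices outside the sketch. Attach a pendant edge to any isolated vertex. This is a normal drawing with $O(k)$ edges, which shows that the sketch belongs to~$\LL_t$. Proposition~\ref{prop:dp} is proved. \qed

\subsection{Formal description of the treewidth reduction}

We turn to Proposition~\ref{prop:reduce}. Let $X$ be the vertex set of the certificate. The family consists of one framed instance~$G^*$ for each choice of the guesses below.

\paragraph{Step 1: the set $X$.}
By Lemma~\ref{lem:cut}, add at most $4s$ vertices to~$X$ so that each component of the scheme of $G-X$ has genus zero or face-width at least three. Guess which vertices of~$X$ are deleted, remove them from $G$ and~$X$, and lower~$d$ accordingly.

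\paragraph{Step 2: cores and flaps.}
Compute the Tutte decomposition of each component of $G-X$. Embed each planar core in the sphere, and give each nonplanar core its induced scheme. All these schemes are polyhedral, and their genera sum to at most~$s$. In each core~$T$, choose a \emph{root face} that contains its adhesion set. The \emph{level} of a node is its distance from the root face, so vertices have odd levels. Nodes of different cores are at infinite distance.

The \emph{flap} of a vertex~$v$ of~$T$ consists of~$v$, its loops, and the part of $G-X$ below the children with adhesion set~$\{v\}$. The flap of an edge~$uv$, other than the parent edge, consists of $u$, $v$, the edges of~$G$ between them, and the part below the children with parent edge~$uv$. A flap is \emph{unsafe} if it contains a neighbor of~$X$ or a nonplanar core. A safe flap of a vertex is planar, and a safe flap of~$uv$ stays planar when $uv$ is added.

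A vertex of~$T$ is \emph{special} if it is on the root face, or if it or one of its edges has an unsafe flap. All special vertices are found in one bottom-up pass.

\paragraph{Step 3: layers and paths.}
Let $L=24k+1$, and guess an odd number $a<2L$, common to all cores. Fix a core~$T$, of genus~$g$, and let $T^+$ be the triangulation formed by~$T$ and its radial graph. Let $A_0$ be the set of vertices of level congruent to~$a$ modulo~$2L$. For $j\equiv a\pmod{2L}$, the \emph{slab}~$j$ is the subgraph of~$T^+$ induced by the positive levels in $[j,j+2L]$.

Let $T^+_i$ be the connected subgraph induced by the levels up to $\max(i,0)$. By Lemma~\ref{lem:contract}, the graph $T^+_{j+2L}/T^+_{j-1}$ has a scheme of genus at most
\[
g_j=\eg(T^+_{j+2L})-\eg(T^+_{j-1}).
\]
Summing over alternate values of~$j$ gives $\sum_jg_j\le2g$. A breadth-first tree of the radial graph gives a spanning tree of this contracted graph, of depth at most $2L+1$.

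If the contracted graph is nonplanar, which happens for at most $2g$ values of~$j$, compute that scheme and a tree--cotree decomposition. Take the at most $2g_j$ tree paths from the ends of the leftover edges to the root. Together with the leftover edges they form a subgraph of full genus. So, by Lemma~\ref{lem:contract}, contracting them leaves a planar graph, with a spanning tree of depth~$O(k)$.

Let $K$ be the set of nodes on these paths, over all~$j$, with the roots excluded. It lies on at most $4g$ radial paths of length $O(k)$, and
\begin{equation}\label{eq:slab}
\text{deleting $K$ from any slab leaves a planar graph of treewidth $O(k)$.}
\end{equation}
Let $A$ consist of~$A_0$, the vertices in~$K$, and the vertices on the faces in~$K$.

\paragraph{Step 4: rings.}
Guess a set $Z'$ of at most $3k$ nodes in the union of the sets~$K$ of all cores. In each core, let $U$ be the set of vertices of~$A$ at distance more than~$15$ from~$Z'$ and from all special vertices.

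Process the cores from the top down, skipping those already discarded. In a core~$T$, discard the flap of each vertex of~$U$, keeping the vertex. Replace the flap of each edge with an end in~$U$ by a single frozen edge. Contract a spanning tree of each component of~$T[U]$ in the embedding of~$T$. Replace each resulting vertex by a ring, that is, by a small facial cycle through its half-edges. Let $T^*$ be the embedded graph into which $T$ is transformed, and $G^*$ the framed graph into which $G$ is transformed.

The sets~$K$ have $O(sk)$ nodes in total, so there are $(s+1)^{O(k)}$ choices for the guesses. Each $G^*$ has size $O(n)$ and is computed in time $k^{O(1)}n$.

\subsection{Correctness of the reduction}

\begin{lemma}
Statement~(i) of Proposition~\ref{prop:reduce} holds.
\end{lemma}
\begin{proof}
In a solution for~$G^*$, delete one edge of each ring and contract the others. Since the ring was facial, the new vertex has the same cyclic order as in Step~4, so it can be expanded into the contracted tree. All flaps that were replaced or discarded are safe. Draw each of them in a thin neighborhood of its frozen edge or next to its vertex. No intersection is created, and each operation takes time linear in the part restored.
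\end{proof}

For~(ii), fix a solution, and guess in Step~1 the vertices of~$X$ that it deletes. Let $Y$ be its set of marked vertices, and let $\Pi$ be the scheme of its non-intersected edges. Then $|Y|\le2k$, $\eg(\Pi)\le s$, and $\Pi$ contains $G-Y$.

For each edge $uv$ of a torso, other than the parent edge, we define a path $Q_{uv}$ of~$G$. If $uv$ is an edge of~$G$, take it. Otherwise take a child with parent edge~$uv$. Go from $u$ to~$v$ along the rest of its root face, or of the child itself if it is a cycle, and replace each edge recursively. For a subgraph $H$ of a core that avoids the parent edge, let $\widehat H\subseteq G$ be its subdivision by these paths.

Such a path meets the part of~$G$ below a descendant core only along the root face of that core and in the flaps of the edges of that face. Therefore, if $H$ and~$H'$ lie in different cores and avoid the vertices of the root faces, then $\widehat H$ and $\widehat{H'}$ are disjoint.

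For a face~$f$ of level at least~$6$, let $H_f$ be the union of the boundaries of the faces that share a vertex with~$f$. It avoids the root face. Call $f$ \emph{good} if $\widehat H_f$ avoids~$Y$ and has genus zero in~$\Pi$, and \emph{bad} otherwise. Let $Z$ be a maximal set of bad faces, over all cores, whose graphs $\widehat H_f$ are disjoint. Then $|Z|\le|Y|+s\le3k$, and every bad face is within distance~$6$ of~$Z$.

Since the core is polyhedral, the boundary of~$f$ is an induced cycle. Each other face that meets it leaves a path outside it, and consecutive such paths share a vertex. So deleting the vertices of~$f$ leaves $H_f$ connected. An induced nonseparating cycle is facial in every scheme of genus zero. Thus
\begin{equation}\label{eq:good}
\text{the subdivided boundary of a good face $f$ is a facial walk of $\widehat H_f$ in~$\Pi$.}
\end{equation}
Note that $H_f$ includes all edges of the core at the vertices of~$f$.

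\begin{lemma}\label{lem:complete}
For some choice of $a$ and~$Z'$, the instance $G^*$ is positive.
\end{lemma}
\begin{proof}
The vertices within distance~$7$ of a face occupy at most eight levels, and $8|Z|<L$. So we can choose~$a$ such that $A_0$ is at distance more than~$7$ from~$Z$. For each $z\in Z$ within distance~$8$ of~$K$, put in~$Z'$ a node of~$K$ within distance~$8$ of~$z$. A vertex of $A\setminus A_0$ within distance~$7$ of~$Z$ is then within distance~$15$ of~$Z'$. Hence all faces at the vertices of~$U$ are good.

In the solution, erase the flaps discarded in Step~4, and keep only the path~$Q_e$ of each replaced flap. These paths avoid~$Y$. By~\eqref{eq:good}, the rotation at each vertex of~$U$ agrees with that of the core, for a suitable local orientation. The signs of the edges of~$T[U]$ then agree too, because the faces along them are preserved and all degrees are at least three. Contracting the trees in the drawing therefore gives the same cyclic orders as in Step~4. Drawing a small circle around each contracted vertex gives a solution for~$G^*$.
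\end{proof}

\begin{lemma}\label{lem:special}
In each core~$T$, all special vertices are within distance $O(1)$ of some set of $O(k)$ nodes.
\end{lemma}
\begin{proof}
At most one flap of~$T$ contains a nonplanar core, so only the neighbors of~$X$ matter. Let $Y_T$ consist of the adhesion set of~$T$, the set $Y\cap V(T)$, and the vertices of~$T$ in each flap that contains a vertex of $Y\setminus V(T)$. Then $|Y_T|=O(k)$.

Among the vertices that are special because of a neighbor of~$X$, choose a maximal family $v_1,\dots,v_m$ at distance more than~$9$ from each other, from $Z\cup Y_T$, and from the root face. It suffices to show that $m=O(k)$.

Let $\Pi_1$ be the subscheme of~$\Pi$ on $\widehat{T-Y_T}$. By 3-connectivity and~\eqref{eq:euler}, it has $O(k)$ components. For each~$i$ there is a path~$W_i$ that leaves~$\Pi_1$, runs in the flap responsible for~$v_i$, and ends with an edge to~$X$. That flap avoids~$Y$. So $W_i$ belongs to~$\Pi$, where it ends at one of at most $|X|+p$ copies of vertices of~$X$. The paths are disjoint except for these ends. By~\eqref{eq:good}, the facial walks of~$\Pi_1$ at the start of~$W_i$ are faces of~$T$ within distance~$3$ of~$v_i$. Hence the paths start in distinct facial walks.

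Add the paths to~$\Pi_1$ one by one. For all but at most $|X|+p$ of them, the last vertex is already present, and the path joins two distinct facial walks. It then merges two components or raises the genus by two. Since $\eg(\Pi)\le s$, this happens $O(k)$ times.
\end{proof}

The next lemma shows that such neighborhoods have only an additive effect on treewidth.

\begin{lemma}\label{lem:balls}
Let $H$ be a connected scheme of genus~$g$. Let $M$ be a set of vertices, each within distance $O(1)$ of one of $m\ge1$ nodes, called centers. If $H-M$ has genus zero and treewidth at most~$w$, then $H$ has treewidth $O(w+m+g)$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the surface of~$H$, and choose a constant $h$ larger than the distance from any vertex of~$M$ to the centers. Let $R$ be the radial subgraph induced by the nodes within distance~$h$ of the centers. Let $\Lambda$ and $\Lambda_0$ be the subspaces of $H_1(\Sigma;\mathbb Z_2)$ spanned by the cycles of~$R$ and of $H-M$. By duality, $\Lambda_0^\perp$ is spanned by the closed curves that avoid $H-M$. Each such curve is contractible or can be pushed into~$R$. So $\Lambda_0^\perp\subseteq\Lambda$, and hence $\Lambda^\perp\subseteq\Lambda_0$.

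Take a breadth-first forest of~$R$ rooted at the centers. Add fewer than $m$ edges to obtain a spanning tree of each component of~$R$, and at most $g$ further edges whose fundamental cycles span~$\Lambda$. The added edges and the forest paths from their ends to the centers form a graph~$W$ with $O(m+g)$ nodes, whose cycles span~$\Lambda$. The cycles of $H-V(W)$ avoid~$W$, so they lie in $\Lambda^\perp\subseteq\Lambda_0$, where the intersection form vanishes. Thus $H-V(W)$ has genus zero.

Let $H'$ be a component of $H-V(W)$. A region of $\Sigma\setminus H'$ with $b\ge2$ boundary walks contributes at least $2(b-1)\ge b$ to the genus of~$\Sigma$. So these regions have at most $g$ boundary walks in total. Follow a shortest radial path of~$H$ from a vertex of $M\cap V(H')$ to a center, stopping if it enters such a region. This shows that, in the spherical embedding of~$H'$, the set $M\cap V(H')$ is within distance $O(1)$ of at most $m+g$ nodes.

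Take a grid minor of~$H'$, of side~$\ell$. Passing to a minor does not increase radial distances, and a grid has a unique embedding in the sphere. So the branch sets that meet~$M$ lie within $O(1)$ rows or columns of the border, or in at most $m+g$ boxes of constant size. The rows and columns that avoid the boxes, trimmed near the border, give a grid minor of $H-M$ of side $\ell-O(m+g)$. Hence $\ell=O(w+m+g)$, which bounds the treewidth of~$H'$ and thus of~$H$.
\end{proof}

\begin{lemma}\label{lem:tw}
The graph $G^*$ of Lemma~\ref{lem:complete} has treewidth $O(k)$.
\end{lemma}
\begin{proof}
We have $|X|=O(k)$, and the adhesion sets of the surviving torsos are untouched. So it suffices to bound the treewidth of $T^*$ for each core~$T$. Let $g\le s$ be its genus.

In~$T^+$, contract each component of $T[A_0]$ and of $T^+-A_0$, and simplify. The cycle space of~$T^+$ maps onto that of the resulting bipartite graph, and the facial triangles map to zero. So this graph has cycle rank at most~$g$, and becomes a forest when at most $g$ components of $T[A_0]$ are deleted. Let $Z_0$ contain a vertex of each of these components and a vertex of each of the at most $4g$ paths of Step~3.

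Let $J$ arise from~$T$ by deleting the components of~$T[A]$ that meet~$Z_0$ and contracting the other components of~$T[A]$. The latter are components of $T[A_0]$ disjoint from~$K$. By the choice of~$Z_0$, each block of~$J$ lies in one component of $T^+-A_0$ together with the adjacent contracted vertices. It is therefore a minor of a slab with $K$ deleted. By~\eqref{eq:slab}, $J$ is planar and has treewidth~$O(k)$.

Let $H$ be the scheme obtained from~$T$ in Step~4 just before the rings are inserted. Let $M$ be the image in~$H$ of all components of $T[A]$ that meet $Z_0\cup(A\setminus U)$. Each vertex of~$M$ is the image of a vertex of $Z_0\cup(A\setminus U)$ or is adjacent to one. By Lemma~\ref{lem:special} and the definition of~$U$, the set $M$ is within distance $O(1)$ of $O(k)$ nodes. Up to loops and parallel edges, $H-M$ is a subgraph of~$J$. A planar graph has no scheme of positive genus and face-width at least three. So, by Lemma~\ref{lem:cut}, adding at most $4g$ vertices to~$M$ makes $H-M$ a scheme of genus zero.

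Let $M^*$ be the set of vertices of~$T^*$ that come from~$M$. Rings bound faces, so inserting them increases distances by at most a constant factor. The scheme $T^*-M^*$ has genus zero. It arises from $H-M$ by replacing some vertices by possibly subdivided facial cycles, so its treewidth is $O(k)$. Apply Lemma~\ref{lem:balls} to $T^*$ and~$M^*$.
\end{proof}

Lemmas~\ref{lem:complete} and~\ref{lem:tw} give~(ii), and Proposition~\ref{prop:reduce} is proved. \qed

\subsection{Shrinking the graph}\label{sec:shrink}

A \emph{patch} is a planar graph~$P$ with a set of terminals; its other vertices are inner. We regard its schemes as sketches without reserved edges. A \emph{move} on such a sketch deletes an edge, applies a rule, or undoes a rule. By Lemma~\ref{lem:local}, moves can be performed inside a larger scheme attached at the terminals, without raising its genus or changing the scheme induced on the other edges.

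A \emph{shrinking} of~$P$ is a smaller patch~$P'$ obtained by deleting edges and inner vertices, contracting edges between inner vertices, and suppressing inner vertices of degree two. It is \emph{faithful} if, for every set $Z$ of terminals, moves can turn every genus-zero scheme of $P'-Z$ into a scheme of $P-Z$. A patch is \emph{irreducible} if it has no faithful shrinking.

\begin{lemma}\label{lem:linear}
There is an absolute constant~$\alpha$ such that every irreducible patch with $b\ge1$ terminals has size at most~$\alpha b$.
\end{lemma}
\begin{proof}
We first show that an irreducible patch~$P$ has treewidth $O(\sqrt b)$. Otherwise, in a plane embedding, $P$ contains a wall of any prescribed constant size in a closed disk without terminals. Choose in the wall a central edge~$e$, a cycle $C$ around~$e$, and a disjoint cycle $C'$ around~$C$. We claim that $P-e$ is faithful.

Given a genus-zero scheme of $P-e-Z$, delete all $C$-bridges attached to~$C$ except the bridge~$B$ that contains~$C'$. The deleted bridges contain no terminals, and $C$ is now a facial walk. We reinsert the missing bridges of~$P$, including the one containing~$e$, as in the plane embedding. Those inside~$C$ go into this face. Each of the others is attached to a segment of~$C$ between consecutive attachments of~$B$, and goes alongside that segment. Only corners at inner vertices are involved, so the insertion can be done edge by edge by undoing (R2) and~(R3). This proves the claim, a contradiction.

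Next, for each~$b$ there are only finitely many irreducible patches. The \emph{type} of a patch records the edges between terminals and, for each~$Z$, the set of sketches of size $O(b)$ to which the rules reduce the genus-zero schemes of $P-Z$. By Lemma~\ref{lem:size}, each such scheme reduces to one. There are finitely many types, and a shrinking with the same type is faithful. Irreducible patches are simple. Label each inner vertex by its set of adjacent terminals, and delete the terminals. Graphs with finitely many vertex labels are well-quasi-ordered by minors in which each branch set contains a vertex with the required label~\cite{RS}. An infinite family of irreducible patches would thus contain two of the same type, one a shrinking of the other, which is impossible.

Let $\varphi(b)<\infty$ be the largest size of an irreducible patch with at most $b$ terminals. Such a patch has a separation of order $O(\sqrt b)$ with at most $2b/3$ terminals strictly on each side. Make the separator vertices terminals. Both sides are then irreducible, since a faithful shrinking of one side is faithful for the whole patch. Hence
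\[
\varphi(b)\le\varphi(b_1)+\varphi(b_2),\qquad b_1+b_2\le b+O(\sqrt b),\qquad b_1,b_2\le\tfrac23b+O(\sqrt b),
\]
for some $b_1,b_2$. This standard recurrence gives $\varphi(b)=O(b)$.
\end{proof}

For a connected vertex set~$C$ of a graph, let $P_C$ consist of~$C$ and the edges incident with it, with terminals~$N(C)$. There are two simple faithful shrinkings. If $P_C$ is planar and $|N(C)|\le1$, we can delete~$C$. If $N(C)=\{u,v\}$ and $P_C+uv$ is planar, we can shrink $P_C$ to the edge~$uv$. Indeed, in a planar scheme of $P_C$, respectively $P_C+uv$, the rules contract $C$ to one vertex, delete the loops and parallel edges, and then remove that vertex. This can be undone, also when terminals have been deleted.

\begin{proof}[Proof of Proposition~\ref{prop:shrink}]
We choose a small constant $\beta$ depending on~$\alpha$, then a large $\rho$, then a small~$\eta$, and finally a large~$\gamma$. Let $W$ be the set of vertices of degree more than $\eta n/k$, so $|W|=O(k)$. Put $G_1=G-W$. If $G_1$ has size at most $n/2$, take $G'=G_1$; a certificate is lifted by adding~$W$. Assume otherwise. There is a set $Y$ of at most $2k$ vertices such that $G_1-Y$ has genus at most~$k$. At most $2\eta n$ edges meet~$Y$, so by Euler's formula $G_1$ has at least $n/10$ vertices.

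Call a connected set $C\subseteq V(G_1)$ a \emph{candidate} if $P_C$ is planar, has at most $\rho$ edges, and has a faithful shrinking. We show that there are $\Omega(n)$ candidates.

The graph $G_1-Y$ becomes planar after deleting $O(\sqrt{kn})$ vertices: delete every $\lceil\sqrt{n/k}\,\rceil$-th breadth-first layer, with the best offset, and cut the slabs as in Step~3 (see~\cite{Eppstein}). Next delete the vertices of degree above a large constant, and apply the planar separator theorem repeatedly~\cite{LT}. We obtain a set $R\supseteq Y$ with $|R|\le\beta n$ such that $P_C$ has at most $\rho$ edges for each component $C$ of $G_1-R$.

The graph $G_1-Y$ has at most $k$ disjoint nonplanar subgraphs. So some set $Y'\supseteq Y$ of $O(\rho k)$ vertices meets every nonplanar subgraph of~$G_1$ with at most $2\rho$ edges. The components $C$ for which $P_C$ meets~$Y'$ have $O(\rho^2(\eta n+k))\le\beta n$ vertices in total.

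Consider the remaining components that are not candidates. Their patches are irreducible, so each has at least two neighbors. No two of them have the same two-element neighborhood $\{u,v\}$, because the union of their patches is planar, which would make $P_C+uv$ planar. By Euler's formula and~\eqref{eq:euler}, their neighborhoods have total size $O(|R|+k)$. By Lemma~\ref{lem:linear}, they have $O(\alpha\beta n)$ vertices. So the components that are candidates cover at least $n/20$ vertices, as required.

The vertices of a candidate have degree at most~$\rho$. Thus we can list all candidates in time $O(n)$, using a fixed finite table of faithful shrinkings, and each candidate meets or is adjacent to $O(1)$ others. Greedily choose $\Omega(n)$ disjoint, pairwise nonadjacent candidates, and shrink their patches $P_i$ to~$P_i'$. The result~$G'$ is a light minor of~$G$ of size at most $(1-\varepsilon)n$.

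Now take a certificate of~$G'$, with vertex set~$Z$ and scheme~$\Pi$. Choose a maximal disjoint family among the subgraphs $P_i'-Z$ that have positive genus in~$\Pi$. It has at most $s$ members; add their vertices to~$Z$. Every $P_i'-Z$ of positive genus loses a vertex. So after $\rho+1$ such rounds all of them have genus zero, and $|Z|=O(y+k)$.

If $Z$ contains an inner vertex of~$P_i'$, discard the edges and inner vertices of~$P_i'$, and put all inner vertices of~$P_i$ in~$Z$ instead. Otherwise, turn $P_i'-Z$ into $P_i-Z$ by a constant number of moves, read from a fixed table. These moves do not raise the genus or change the schemes induced on the other patches. Adding $W$ to~$Z$ gives the required certificate of~$G$.
\end{proof}

\subsection{End of proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:dp} and~\ref{prop:reduce}, a certificate of order $O(k)$ lets us solve an instance in the claimed time. If the instance is positive, we also obtain a certificate of order at most~$2k$. It remains to find the first certificate.

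We use an auxiliary problem of the same kind, with one color and parameter $k'=O(k)$. It is chosen so that, if $G$ is positive for the original problem, every light minor of~$G$ is positive for the auxiliary one.

In case~(a), it asks to delete at most $2k$ vertices so that the rest embeds in~$\surf$. This property is inherited by minors.

In case~(b), it asks for a normal drawing on~$\surf$ with at most $4\rho^2r$ crossings. In a light minor of~$G$, vertices correspond to disjoint trees of~$G$ and edges to internally disjoint paths between them. A vertex whose tree is nontrivial has degree at most~$2\rho$. In a drawing of~$G$, place each vertex at a root of its tree, and route its edges side by side along the tree. Each edge of~$G$ is followed by at most $2\rho$ strands, so each crossing becomes at most $4\rho^2$ crossings. This bound does not depend on the number of operations that produced the light minor.

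The following procedure takes a light minor~$H$ of~$G$ and returns a certificate of order at most~$2k'$. Remove loops and parallel edges; they can be put back into any certificate at no cost. If $H$ has size less than~$\gamma k$, then $V(H)$ is a certificate of order~$O(k)$. Otherwise apply Proposition~\ref{prop:shrink}, recurse on the smaller graph, and lift the result to a certificate of~$H$ of order~$O(k)$. In either case, use this certificate to solve the auxiliary problem on~$H$, which gives a certificate of order at most~$2k'$.

If $G$ is positive, all its minors have certificates of order at most~$2k$, so no step fails. Hence we may reject if a graph does not shrink enough or an auxiliary instance is negative. The sizes decrease geometrically, so the total time is within the claimed bound. Finally, we use the certificate returned for~$G$ to solve the original problem.
\end{proof}

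\section{Applications: faster algorithms for crossing number variants}\label{sec:appl}

Stable classes for the following problems are constructed in~\cite[Section~5]{CH}, where the definitions can be found. Membership in them can be tested in at most single-exponential time, so the term with~$\delta$ is absorbed.

\begin{corollary}
On a surface of topological size~$s$, one can decide in time $(s+1)^{O(s+t)}\cdot n$ whether each of the following is at most~$t$: the traditional crossing number; the $\ell$-planar, $\ell$-quasi-planar, min-$\ell$-planar, and $\ell$-gap crossing numbers, for any~$\ell$; the fan-crossing and fan-crossing free crossing numbers; and the joint crossing number of two graphs. In the plane, the weakly and strongly fan-planar crossing numbers can be decided in time $2^{O(t)}\cdot n$.
\end{corollary}
\begin{proof}
The classes consist of normal drawings with at most $t$ crossings and at most two colors. Apply Theorem~\ref{thm:main}(b) with $r=2t$.
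\end{proof}

\begin{corollary}
One can decide in time $(g+m+1)^{O(g+m+1)}\cdot n$ whether a graph embeds in a given connected closed surface of genus~$g$ after at most $m$ edge removals, after at most $m$ vertex splits, or after at most $m$ vertex deletions.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main}(a) to the class of embeddings, with $c=1$ and $r=0$.
\end{proof}

The first two cases are the skewness and the splitting number. The third extends the planar bound of~\cite{JLS} to all surfaces, which is the improvement conjectured in~\cite{KP}.

\section{A lower bound for the framework}\label{sec:lower}

The Exponential Time Hypothesis (ETH)~\cite{IPZ} implies that 3-SAT with $\nu$ variables cannot be solved in time $2^{o(\nu)}$.

\begin{theorem}
Assume ETH. Consider the problem of Theorem~\ref{thm:main} on the sphere, with normal drawings, $p=q=d=0$, and a polynomial-time membership algorithm. No algorithm solves it for all such classes in time $2^{o(r)}n^{O(1)}$ when $c=3$, or in time $r^{o(r)}n^{O(1)}$ when $c\le r$.
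\end{theorem}
\begin{proof}
Let $c\ge3$, and let $\phi$ be a 3-SAT formula with $\lfloor t\log_2(c-1)\rfloor$ variables. Fix a polynomial-time map from the words of length~$t$ over $\{2,\dots,c\}$ onto its assignments.

Let $\DD$ contain all normal drawings with fewer than $t$ crossings. Let it also contain the normal drawings with exactly $t$ crossings that satisfy the following condition. The intersected edges of color~$1$ form a path of length~$t$, each is crossed by an edge of another color, and these colors, read from one of the two ends, spell a satisfying assignment. This class is stable, since removing an intersected edge leaves fewer than $t$ crossings. We can take $r=2t$.

To build~$G$, start with a path of length~$t$ and extend each of its edges to a copy of~$K_5$ with three new vertices. In each copy, replace one edge between new vertices by a path with $c-1$ edges, colored $2,\dots,c$. All other edges get color~$1$.

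Every normal drawing of~$G$ has at least $t$ crossings, so a drawing in~$\DD$ spells a satisfying assignment. Conversely, $K_5$ can be drawn with a single crossing between any two disjoint edges, so every word is spelled by some drawing of~$G$. Hence $G$ is positive if and only if $\phi$ is satisfiable. Take $c=3$ and $c=t+1$, respectively.
\end{proof}

Thus the bound $K^{O(K)}\cdot n$ that Theorem~\ref{thm:main}(a) gives for the combined parameter $K=c+s+r+p+q$ of~\cite{CH} is optimal under ETH, up to the constant in the exponent. So is the bound of part~(b) on the sphere with three colors.

\section{Conclusions}\label{sec:concl}

\paragraph{Limitations.}
The constants of Section~\ref{sec:shrink} come from a well-quasi-ordering argument, and we have no explicit bounds for them. Our algorithms decide the problem and return the data of Proposition~\ref{prop:dp}; we have not addressed the computation of a full representation of the drawing, as done in~\cite[Section~7]{CH}. The lower bound uses classes~$\DD$ tailored to a formula, so it says nothing about the traditional crossing number.

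\paragraph{Possible extensions.}
We do not know whether the traditional crossing number can be decided in time $2^{o(t)}n^{O(1)}$. We also do not know whether the base~$k$ in Theorem~\ref{thm:main}(a) can be made constant for the genus, the skewness, or vertex planarization. Our argument for~(b) does not extend directly, because modifications may cut the tree of Lemma~\ref{lem:tree} into many parts that can be permuted.

\begin{thebibliography}{99}\small

\bibitem{BL} L.~Babai and E.~M. Luks. Canonical labeling of graphs. STOC 1983.

\bibitem{Baker} B.~S. Baker. Approximation algorithms for NP-complete problems on planar graphs. \emph{J. ACM} 41, 1994.

\bibitem{Barnette} D.~Barnette. Trees in polyhedral graphs. \emph{Canad. J. Math.} 18, 1966.

\bibitem{BST} J.~Baste, I.~Sau, and D.~M. Thilikos. Hitting minors on bounded treewidth graphs. IV. An optimal algorithm. \emph{SIAM J. Comput.} 52, 2023.

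\bibitem{Bodlaender} H.~L. Bodlaender. A linear-time algorithm for finding tree-decompositions of small treewidth. \emph{SIAM J. Comput.} 25, 1996.

\bibitem{CCL} S.~Cabello, \'E.~Colin de Verdi\`ere, and F.~Lazarus. Algorithms for the edge-width of an embedded graph. \emph{Comput. Geom.} 45, 2012.

\bibitem{CH} \'E.~Colin de Verdi\`ere and P.~Hlin\v{e}n\'y. A unified FPT framework for crossing number problems. arXiv:2410.00206; extended abstract in ESA 2025.

\bibitem{CM} \'E.~Colin de Verdi\`ere and T.~Magnard. An FPT algorithm for the embeddability of graphs into two-dimensional simplicial complexes. arXiv:2107.06236.

\bibitem{DHM} E.~D. Demaine, M.~Hajiaghayi, and B.~Mohar. Approximation algorithms via contraction decomposition. \emph{Combinatorica} 30, 2010.

\bibitem{DFT} F.~Dorn, F.~V. Fomin, and D.~M. Thilikos. Catalan structures and dynamic programming in $H$-minor-free graphs. \emph{J. Comput. Syst. Sci.} 78, 2012.

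\bibitem{Eppstein} D.~Eppstein. Dynamic generators of topologically embedded graphs. SODA 2003.

\bibitem{FLMS} F.~V. Fomin, D.~Lokshtanov, N.~Misra, and S.~Saurabh. Planar $\mathcal F$-deletion: approximation, kernelization and optimal FPT algorithms. FOCS 2012.

\bibitem{GRS} J.~F. Geelen, R.~B. Richter, and G.~Salazar. Embedding grids in surfaces. \emph{European J. Combin.} 25, 2004.

\bibitem{GKST} P.~A. Golovach, S.~G. Kolliopoulos, G.~Stamoulis, and D.~M. Thilikos. Finding irrelevant vertices in linear time on bounded-genus graphs. SODA 2025; arXiv:1907.05940.

\bibitem{Grohe} M.~Grohe. Computing crossing numbers in quadratic time. \emph{J. Comput. Syst. Sci.} 68, 2004.

\bibitem{HKP} T.~Hamm, F.~Klute, and I.~Parada. Computing crossing numbers with topological and geometric restrictions. arXiv:2412.13092.

\bibitem{HT} J.~E. Hopcroft and R.~E. Tarjan. Dividing a graph into triconnected components. \emph{SIAM J. Comput.} 2, 1973.

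\bibitem{IPZ} R.~Impagliazzo, R.~Paturi, and F.~Zane. Which problems have strongly exponential complexity? \emph{J. Comput. Syst. Sci.} 63, 2001.

\bibitem{JLS} B.~M.~P. Jansen, D.~Lokshtanov, and S.~Saurabh. A near-optimal planarization algorithm. SODA 2014.

\bibitem{KMR} K.~Kawarabayashi, B.~Mohar, and B.~Reed. A simpler linear time algorithm for embedding graphs into an arbitrary surface and the genus of graphs of bounded tree-width. FOCS 2008.

\bibitem{KR} K.~Kawarabayashi and B.~Reed. Computing crossing number in linear time. STOC 2007.

\bibitem{Klein} P.~N. Klein. A linear-time approximation scheme for TSP in undirected planar graphs with edge-weights. \emph{SIAM J. Comput.} 37, 2008.

\bibitem{KP} T.~Kociumaka and M.~Pilipczuk. Deleting vertices to graphs of bounded genus. \emph{Algorithmica} 81, 2019; arXiv:1706.04065.

\bibitem{Korhonen} T.~Korhonen. A single-exponential time 2-approximation algorithm for treewidth. FOCS 2021.

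\bibitem{LT} R.~J. Lipton and R.~E. Tarjan. Applications of a planar separator theorem. \emph{SIAM J. Comput.} 9, 1980.

\bibitem{LPSSXZ} D.~Lokshtanov, F.~Panolan, S.~Saurabh, R.~Sharma, J.~Xue, and M.~Zehavi. Crossing number in slightly superexponential time (extended abstract). SODA 2025, 1412--1424.

\bibitem{Mohar} B.~Mohar. A linear time algorithm for embedding graphs in an arbitrary surface. \emph{SIAM J. Discrete Math.} 12, 1999.

\bibitem{MT} B.~Mohar and C.~Thomassen. \emph{Graphs on Surfaces}. Johns Hopkins University Press, 2001.

\bibitem{MST} L.~Morelle, I.~Sau, and D.~M. Thilikos. Graph modification of bounded size to minor-closed classes as fast as vertex deletion. ESA 2025; arXiv:2504.16803.

\bibitem{MR} M.~M\"unch and I.~Rutter. Parameterized algorithms for beyond-planar crossing numbers. GD 2024.

\bibitem{RS} N.~Robertson and P.~Seymour. Graph minors XXIII. Nash-Williams' immersion conjecture. \emph{J. Combin. Theory Ser. B} 100, 2010.

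\bibitem{RST} N.~Robertson, P.~Seymour, and R.~Thomas. Quickly excluding a planar graph. \emph{J. Combin. Theory Ser. B} 62, 1994.

\bibitem{RV} N.~Robertson and R.~Vitray. Representativity of surface embeddings. In \emph{Paths, Flows, and VLSI-Layout}, Springer, 1990.

\bibitem{Schaefer} M.~Schaefer. The graph crossing number and its variants: a survey. \emph{Electron. J. Combin.}, DS21, ninth edition, 2026.

\bibitem{ST} P.~Seymour and R.~Thomas. Call routing and the ratcatcher. \emph{Combinatorica} 14, 1994.

\bibitem{SL} M.~Singh and L.~C. Lau. Approximating minimum bounded degree spanning trees to within one of optimal. STOC 2007.

\end{thebibliography}
\end{document}
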